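\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper, left=2.7cm, right=2.7cm, top=3.5cm, bottom=2cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZG}{\ZZ G}
\newcommand{\htop}{h_{\mathrm{top}}}

\title{Completely positive entropy and specification\\ for expansive algebraic actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

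\begin{document}

\maketitle

\begin{abstract}
We show that an expansive algebraic action of a polycyclic-by-finite group has the specification property if and only if it has completely positive entropy, which confirms a conjecture of Chung and Li. In fact, such an action is the image of a full shift under a map built from finitely many homoclinic points. We obtain the same characterization for finitely presented expansive actions of all amenable groups with a coherent integral group ring, together with a result for non-expansive actions of finite entropy. Finally, we give an algebraic subshift of finite type on the lamplighter group which shows that the characterization fails for general amenable groups.
\end{abstract}

\section{Introduction}

Specification was introduced by Bowen~\cite{Bow71} in his study of Axiom A diffeomorphisms and was carried over to $\ZZ^d$-actions by Ruelle~\cite{Rue73}. It asks that any pieces of orbits which are far enough from each other in the acting group be followed by a single orbit. A system with specification has completely positive entropy (CPE), meaning that none of its non-trivial factors has zero entropy. For general systems the converse fails, since a system with CPE need not even be transitive~\cite{Bla92}.

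The situation is different for algebraic actions, that is, actions by automorphisms of a compact abelian group $X$. Using commutative algebra, Lind and Schmidt~\cite{LS99} proved that three properties of an expansive algebraic $\ZZ^d$-action are equivalent: CPE, density of the group $\Delta(X)$ of homoclinic points, and specification. Chung and Li~\cite{CL15} extended the equivalence of the first two properties to polycyclic-by-finite groups, and Barbieri, Garc\'ia-Ramos and Li~\cite{BGL22} extended it to finitely presented actions of many other amenable groups. Chung and Li also showed that the usual variants of specification coincide for expansive algebraic actions, and they conjectured that for polycyclic-by-finite groups specification is equivalent to the other two properties (\cite[Conjecture 6.5]{CL15}; we follow the formulation in~\cite[Section 1]{Li19}). Beyond $\ZZ^d$, specification is known for expansive principal actions~\cite{DS07,Ren18}, whose homoclinic group has an explicit generator. We are not aware of further progress on the conjecture. In this paper we prove it.

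{\renewcommand{\thetheorem}{\ref{thm:conjecture}}
\begin{theorem}
An expansive algebraic action of a polycyclic-by-finite group has CPE if and only if it has weak specification. In that case it also has strong and homoclinic specification, and it is a factor of a full shift.
\end{theorem}
\addtocounter{theorem}{-1}}

The factor map has a concrete form. We say that $X$ has a homoclinic coding if there are finitely many summable homoclinic points such that every point of $X$ is a sum of their translates, with integer coefficients bounded by a fixed constant. Codings of this kind go back to Vershik~\cite{Ver92} and to Einsiedler and Schmidt~\cite{ES97}. Density of $\Delta(X)$ only says that every point is a limit of finite sums of homoclinic points, with no control on the summands or on the coefficients. Obtaining that control is the content of the conjecture.

Our proof requires less than the Noetherian property of the group ring $\ZG$. It is enough that $\ZG$ be coherent, which also holds for the solvable Baumslag--Solitar groups and, more generally, for ascending HNN extensions of polycyclic groups~\cite{BS79}. Let $G$ be a countable amenable group. The full result is the following.

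{\renewcommand{\thetheorem}{\ref{thm:main}}
\begin{theorem}
Suppose that $\ZG$ is coherent and let $(X,\sigma)$ be a finitely presented expansive algebraic action. The following are equivalent.
\begin{enumerate}[(i)]
\item $X$ has CPE.
\item $\Delta(X)$ is dense in $X$.
\item $X$ has a homoclinic coding.
\item $X$ has weak specification.
\item $X$ has strong specification.
\item $X$ has homoclinic specification.
\end{enumerate}
\end{theorem}
\addtocounter{theorem}{-1}}

We adapt the two arguments with which Barbieri and Garc\'ia-Ramos~\cite{BG21} relate entropy to asymptotic pairs in systems with the pseudo-orbit tracing property (POTP). In the first one, which has antecedents in~\cite{Sch95,Mey19}, two orbits that agree on the boundary of a F\o lner set are found by counting and are then spliced into an asymptotic pair. In the second one, copies of an asymptotic pair are inserted independently along a separated set, and this produces entropy. Their theorem does not apply here, because Bhattacharya found an expansive algebraic action of a polycyclic group without the POTP (see~\cite[Section 1]{BGL22}). We therefore splice the integer vectors which encode points, in the spirit of~\cite{BGL22}. We run the second argument with arbitrarily large multiples of a homoclinic point. Since the entropy is finite, this shows that the translates of homoclinic points satisfy many linear relations.

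The new step is to use these relations as the equations of an auxiliary compact group, and to show that this group maps onto the closure of the homoclinic points. Lifting its elements to bounded real vectors then gives the bound on the coefficients. For principal $\ZZ^d$-actions this map reduces to the multiplication by a polynomial used in~\cite{SV09,LSV13}. The step works over every amenable group, and it does not need expansivity once the group $\Delta^1(X)$ of summable homoclinic points is used in place of $\Delta(X)$.

{\renewcommand{\thetheorem}{\ref{thm:coding}}
\begin{theorem}
Let $(X,\sigma)$ be an algebraic action which is either expansive, or finitely presented and of finite entropy. Let $N$ be a finitely generated submodule of $\Delta^1(X)$. If $N$ is finitely presented, or if $\ZG$ has no zero divisors, then $\overline{N}$ has a homoclinic coding.
\end{theorem}
\addtocounter{theorem}{-1}}

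As a consequence, a finitely generated algebraic action of a polycyclic-by-finite group with finite entropy and dense summable homoclinic points has specification (Corollary~\ref{cor:nonexpansive}). For the $\ZZ^d$-actions defined by atoral polynomials this was proved by Lind, Schmidt and Verbitskiy~\cite{LSV13}.

Finally, we show that Theorem~\ref{thm:main} needs some hypothesis on the group, even for subshifts of finite type (SFTs), which do have the POTP.

{\renewcommand{\thetheorem}{\ref{thm:lamplighter}}
\begin{theorem}
There is an algebraic SFT on the lamplighter group which has a dense homoclinic group and CPE but does not have weak specification.
\end{theorem}
\addtocounter{theorem}{-1}}

\section{Background}

Throughout the paper $G$ is a countably infinite amenable group with identity $1_G$, and $F\Subset G$ means that $F$ is a non-empty finite subset. We fix a \textbf{F\o lner sequence} $(\Phi_j)_{j\in\NN}$, so that $|K\Phi_j\setminus\Phi_j|/|\Phi_j|\to 0$ for all $K\Subset G$. Given $P\Subset G$, a set $H\subset G$ is \textbf{$P$-separated} if the sets $Ph$ with $h\in H$ are pairwise disjoint. A maximal $P$-separated subset $H$ of $F\Subset G$ satisfies $F\subset P^{-1}PH$, and therefore
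\begin{equation}\label{eq:separated}
|H|\geq |F|/|P|^2.
\end{equation}

\subsection{Entropy and asymptotic pairs}

Let $(X,T)$ be an action of $G$ by homeomorphisms of a compact metric space $(X,d)$. For $F\Subset G$ and $\varepsilon>0$, let $s(F,\varepsilon)$ be the largest size of a subset of $X$ in which any two distinct points $x,x'$ satisfy $d(T^gx,T^gx')>\varepsilon$ for some $g\in F$. The \textbf{topological entropy} is
\[
\htop(X)=\sup_{\varepsilon>0}\,\limsup_{j\to\infty}\frac{\log s(\Phi_j,\varepsilon)}{|\Phi_j|}.
\]
The action has \textbf{CPE} if all of its factors with more than one point have positive entropy. For algebraic actions this is equivalent to completely positive entropy of the Haar measure~\cite{CL15}.

The action is \textbf{expansive} if there is $\varepsilon>0$ such that $\sup_g d(T^gx,T^gx')>\varepsilon$ whenever $x\neq x'$. A pair $(x,x')$ is \textbf{asymptotic} if $d(T^gx,T^gx')\to 0$ as $g$ leaves every finite set. The only result of~\cite{BG21} that we quote is the following special case of their description of entropy pairs.

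\begin{theorem}[{\cite[Section 4]{BG21}}]\label{thm:BG}
Let $X$ be a $G$-SFT with a fully supported invariant measure. If the asymptotic pairs are dense in $X^2$, then every off-diagonal pair is an entropy pair. In particular, $X$ has CPE.
\end{theorem}

\subsection{Specification}

The following notions come from~\cite[Definition 5.1]{LS99} and~\cite[Definition 6.1]{CL15}.

\begin{definition}
We say that $(X,T)$ has \textbf{weak specification} if for every $\varepsilon>0$ there is a symmetric $S\Subset G$ with the following property. Given $F_1,\dots,F_r\Subset G$ with $SF_i\cap F_j=\varnothing$ for $i\neq j$, and given $x^1,\dots,x^r\in X$, there is $y\in X$ such that
\[
d(T^gy,T^gx^j)\leq\varepsilon\quad\text{for all $1\leq j\leq r$ and $g\in F_j$.}
\]
We say that it has \textbf{strong specification} if $S$ can be chosen so that, in addition, $y$ can be taken to be fixed by any given subgroup $H\leq G$ which satisfies $SF_i\cap F_jh=\varnothing$ for all $i,j$ and all $h\in H\setminus\{1_G\}$.
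\end{definition}

\begin{remark}\label{rem:specCPE}
Weak specification passes to factors, and it forces positive entropy when the space has more than one point~\cite[Section 5]{Li19}. Hence it implies CPE.
\end{remark}

\subsection{Algebraic actions}

Let $\TT=\RR/\ZZ$. We write products in $\ZG$ and in the real Banach algebra $\ell^1(G)$ as convolutions,
\[
(fy)_h=\sum_{g\in G}f_g\,y_{g^{-1}h}.
\]
The same formula defines a left action of $\ZG$ on $\RR^G$ and on $\TT^G$, and a left action of $\ell^1(G)$ on $\ell^\infty(G)$. These operations extend to matrices. Vectors are columns unless we indicate otherwise, and $(\ZG)^{1\times k}$ denotes the module of rows of length $k$. For a vector $y$ we denote by $\|y_h\|$ the largest absolute value of its entries at $h\in G$. For a matrix $A$ over $\ZG$ we denote by $\|A\|$ the sum of the absolute values of all its coefficients. The involution $f^*=\sum_g f_gg^{-1}$, combined with transposition, exchanges rows with columns and left modules with right modules.

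Let $\pi\colon(\RR^G)^k\to(\TT^G)^k$ be the reduction modulo $1$, and fix a compatible translation-invariant metric $d$ on $(\TT^G)^k$. The group $G$ acts on all of these spaces by the \textbf{shift} $(\sigma^gx)_h=x_{hg}$, which commutes with convolution on the left.

The characters of $(\TT^G)^k$ are the maps $x\mapsto(ax)_{1_G}$ with $a\in(\ZG)^{1\times k}$. For a left submodule $J\subset(\ZG)^{1\times k}$ we set
\[
X_J=\{x\in(\TT^G)^k : ax=0\text{ for all }a\in J\}.
\]
This is a closed shift-invariant subgroup, and by Pontryagin duality the characters that vanish on it are exactly the elements of $J$. An algebraic action is \textbf{finitely generated} if it is isomorphic to some $(X_J,\sigma)$, and \textbf{finitely presented} if moreover $J$ is finitely generated. When $J$ is generated by the rows of a matrix $A$ we write $X_A$ for $X_J$.

\begin{theorem}[{\cite[Theorem 3.1]{CL15}}]\label{thm:CL}
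Every expansive algebraic action is finitely generated. The action $(X_J,\sigma)$ is expansive if and only if $J$ contains the rows of a matrix $B\in M_k(\ZG)$ which is invertible in $M_k(\ell^1(G))$.
\end{theorem}

The ring $\ZG$ is \textbf{coherent} if the kernel of every homomorphism between finitely generated free modules is finitely generated. Because of the involution, we need not distinguish between left and right in this definition, nor in that of a Noetherian group ring. Noetherian rings are coherent, and $\ZG$ is Noetherian when $G$ is polycyclic-by-finite~\cite{Hal54}.

\subsection{Homoclinic points and codings}

Let $X=X_J$. A point $x\in X$ is \textbf{homoclinic} if $(x,0)$ is asymptotic, that is, if $x_g\to0$ as $g$ leaves every finite set. We denote the group of homoclinic points by $\Delta(X)$, and the subgroup of \textbf{summable homoclinic points} by
\[
\Delta^1(X)=X\cap\pi(\ell^1(G)^k).
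\]
Both are right $\ZG$-modules under convolution, since $xg=\sigma^{g^{-1}}x$.

\begin{remark}[{\cite[Theorem 5.6]{CL15}}]\label{rem:summable}
If $X$ is expansive then $\Delta(X)=\Delta^1(X)$. Indeed, a homoclinic point has a lift $y$ which tends to $0$. With $B$ as in Theorem~\ref{thm:CL}, the vector $By$ is integer valued and tends to $0$, so it is finitely supported. Hence $y=B^{-1}(By)$ is summable.
\end{remark}

\begin{definition}
We say that $X$ has \textbf{homoclinic specification} if for every $\varepsilon>0$ there is $S\Subset G$ such that for all $F\Subset G$ and $x\in X$ some $y\in\Delta(X)$ satisfies $d(\sigma^gy,\sigma^gx)\leq\varepsilon$ for $g\in F$ and $d(\sigma^gy,0)\leq\varepsilon$ for $g\notin SF$.
\end{definition}

For an integer $M\geq1$ let $\Sigma_M^m=(\{-M,\dots,M\}^G)^m$, which is a full shift. A matrix $w\in M_{k\times m}(\ell^1(G))$ defines a map
\[
\xi_w\colon\Sigma_M^m\to(\TT^G)^k,\qquad \xi_w(c)=\pi(wc).
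\]
This map commutes with the shift, and it is continuous by dominated convergence.

\begin{definition}
We say that a closed shift-invariant subgroup $Y\subset(\TT^G)^k$ has a \textbf{homoclinic coding} if $Y=\xi_w(\Sigma^m_M)$ for some $m$, $M$ and $w$.
\end{definition}

\begin{lemma}\label{lem:codingspec}
If $Y$ has a homoclinic coding, then it has weak, strong and homoclinic specification.
\end{lemma}

\begin{proof}
Let $\varepsilon>0$. By uniform continuity there is a symmetric $K\Subset G$ containing $1_G$ such that $d(\xi_w(c),\xi_w(c'))\leq\varepsilon$ whenever $c,c'\in\Sigma_M^m$ agree on $K$. Thus $d(\sigma^g\xi_w(c),\sigma^g\xi_w(c'))\leq\varepsilon$ whenever they agree on $Kg$. Let $S=K^2$.

Consider sets $F_j$, points $x^j=\xi_w(c^j)$ and a subgroup $H$ as in the definition of strong specification. The sets $KF_jh$, indexed by $1\leq j\leq r$ and $h\in H$, are pairwise disjoint. Define $c_{gh}=c^j_g$ for $g\in KF_j$ and $h\in H$, and let $c$ vanish elsewhere. Then $\xi_w(c)$ is fixed by $H$ and is the required point. The case $H=\{1_G\}$ gives weak specification.

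Finally, given $x=\xi_w(c)$ and $F\Subset G$, let $c'$ be equal to $c$ on $KF$ and to $0$ elsewhere. The point $\xi_w(c')$ is homoclinic. Moreover, $c'$ agrees with $c$ on $Kg$ for $g\in F$, and it vanishes on $Kg$ for $g\notin SF$.
\end{proof}

\section{Homoclinic codings over amenable groups}

We begin with the splicing operation. For a set $F\subset G$ we denote by $y1_F$ the vector which equals $y$ on $F$ and vanishes elsewhere.

\begin{lemma}\label{lem:splice}
Let $A\in M_{n\times k}(\ZG)$ and let $S\Subset G$ be a symmetric set containing $1_G$ and the supports of the entries of $A$. If $y\in(\RR^G)^k$ satisfies $Ay=0$ and vanishes on $S^2F\setminus F$, then $A(y1_F)=0$.
\end{lemma}

\begin{proof}
The value of $A(y1_F)$ at $h$ depends only on the restriction of $y1_F$ to $Sh$. If $Sh$ misses $F$, this restriction is zero. Otherwise $Sh\subset S^2F$, and on this set $y1_F$ coincides with $y$.
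\end{proof}

The next lemma is the linear version of the boundary counting argument. It is essentially due to Elek~\cite{Ele03}, and we include the short proof.

\begin{lemma}\label{lem:elek}
Let $A\in M_{n\times k}(\ZG)$. The real span of $\{\kappa\in(\ZG)^k : A\kappa=0\}$ is dense in $\{y\in\ell^2(G)^k : Ay=0\}$. The same holds for the rows $z$ which solve $zA=0$.
\end{lemma}

\begin{proof}
The solutions supported on a given finite set are those of a finite linear system with integer coefficients. So the real span in the statement consists of all finitely supported real solutions. Let $\mathcal H$ be its orthogonal complement inside the space of $\ell^2$ solutions, and let $\Pi$ be the orthogonal projection onto $\mathcal H$. As $\Pi$ commutes with the shift, the number
\[
\tau=\sum_{i=1}^k\langle\Pi\delta_{i,g},\delta_{i,g}\rangle=\sum_{i=1}^k\|\Pi\delta_{i,g}\|_2^2
\]
does not depend on $g$, where $(\delta_{i,g})$ is the standard basis. We must show that $\tau=0$.

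Let $S$ be as in Lemma~\ref{lem:splice} and $F\Subset G$. If $y\in\mathcal H$ vanishes on $S^2F\setminus F$, then $y1_F$ is a finitely supported solution, and so $\|y1_F\|_2^2=\langle y,y1_F\rangle=0$. Hence the restrictions to $F$ of the elements of $\mathcal H$ form a space of dimension at most $k|S^2F\setminus F|$. Let $\Pi_F$ be the projection $y\mapsto y1_F$. The positive contraction $\Pi_F\Pi\Pi_F$ has trace $\tau|F|$, and its rank is at most that dimension. Thus $\tau|F|\leq k|S^2F\setminus F|$. Taking $F=\Phi_j$ and letting $j\to\infty$ gives $\tau=0$.

The statement for rows follows by applying the involution.
\end{proof}

The following lemma is the only place in this section where expansivity or finite entropy is used. It is contained in the results of~\cite{CL15} on $1$-expansive actions.

\begin{lemma}\label{lem:injective}
Suppose that $X_J$ is expansive, or that $J$ is finitely generated and $\htop(X_J)<\infty$. Then $J$ contains the rows of a matrix $A$ such that $y\mapsto Ay$ is injective on $\ell^1(G)^k$.
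\end{lemma}

\begin{proof}
In the first case take the matrix of Theorem~\ref{thm:CL}. In the second case let the rows of $A$ generate $J$, and suppose that $A$ is not injective on $\ell^1(G)^k$. By Lemma~\ref{lem:elek} there is a non-zero $\kappa\in(\ZG)^k$ with $A\kappa=0$. Then $\kappa\theta\in X_J$ for all $\theta\in\TT^G$.

Choose a non-zero entry $\kappa_i$, let $P$ be its support, fix $p\in P$ and let $q=(\kappa_i)_p$. Let $H$ be a maximal $P$-separated subset of $F\Subset G$. If $\theta$ is supported on $H$, then for $h\in H$ the $i$-th entry of $\sigma^h(\kappa\theta)$ at $p$ equals $q\theta_h$. Given $L\geq 2$, we let the values $q\theta_h$ range independently over $\frac1L\ZZ/\ZZ$. This gives $s(F,\varepsilon)\geq L^{|H|}$ for some $\varepsilon>0$ which does not depend on $F$. By~\eqref{eq:separated} we get $\htop(X_J)\geq|P|^{-2}\log L$ for all $L$, a contradiction.
\end{proof}

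Let $w\in M_{k\times m}(\ell^1(G))$ be a matrix whose columns $w_1,\dots,w_m$ project to points of $X_J$. We define its \textbf{module of relations} as the right module
\[
\mathcal R_w=\{r\in(\ZG)^m : \pi(wr)=0\}=\{r\in(\ZG)^m : wr\in(\ZG)^k\}.
\]
The two sets agree because a summable integer vector is finitely supported. The submodule of $\Delta^1(X_J)$ generated by $\pi(w_1),\dots,\pi(w_m)$ is isomorphic to $(\ZG)^m/\mathcal R_w$. We now insert independent multiples of a homoclinic point along a separated set in order to show that $\mathcal R_w$ is large.

\begin{lemma}\label{lem:insertion}
Let $X_J$ be as in Lemma~\ref{lem:injective} and let $w$ be as above. If $z\in(\ZG)^{1\times m}$ satisfies $zr=0$ for all $r\in\mathcal R_w$, then $z=0$.
\end{lemma}

\begin{proof}
Let $A\in M_{n\times k}(\ZG)$ be given by Lemma~\ref{lem:injective}, and let $S$ be as in Lemma~\ref{lem:splice}. Suppose that $z_i\neq0$ and let $P$ be the support of $z_i$. Fix $L\in\NN$, and choose $K\Subset G$ containing $1_G$ such that
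\[
L\sum_{g\notin K}\|(w_i)_g\|<\frac{1}{2\|A\|}\leq\frac12.
\]
Let $F\Subset G$ and let $H$ be a maximal $P$-separated subset of $F$. Denote by $\mathcal C$ the set of elements of $\ZG$ supported on $H$ with coefficients in $\{0,\dots,L\}$.

For $c\in\mathcal C$, let $y(c)$ be the lift of $\pi(w_ic)$ with values in $[-\frac12,\frac12)$. If $h\notin KF$ then $\|(w_ic)_h\|<1/(2\|A\|)$. So $y(c)$ agrees with $w_ic$ outside $KF$, and in particular it is summable. The vector $Ay(c)$ is integer valued because $\pi(w_ic)\in X_J$, and it is bounded by $\|A\|$. Outside $SKF$ it is bounded by $\frac12$, and therefore it vanishes there. It follows that $Ay(c)$ takes at most $(2\|A\|+1)^{n|SKF|}$ values as $c$ ranges over $\mathcal C$.

We claim that $c\mapsto Ay(c)$ is injective. If $Ay(c)=Ay(c')$, then $y(c)=y(c')$ by the choice of $A$. Hence $\pi(w_i(c-c'))=0$, so the column with $c-c'$ in position $i$ and zeros elsewhere lies in $\mathcal R_w$. Thus
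\[
0=z_i(c-c')=\sum_{h\in H}(c_h-c'_h)\,z_ih.
\]
The elements $z_ih$ are non-zero and have pairwise disjoint supports $Ph$, so $c=c'$.

Together with~\eqref{eq:separated}, the claim gives
\[
(L+1)^{|F|/|P|^2}\leq|\mathcal C|\leq(2\|A\|+1)^{n|SKF|}.
\]
Taking $F=\Phi_j$ and letting $j\to\infty$ we obtain $L+1\leq(2\|A\|+1)^{n|P|^2}$. The right-hand side does not depend on $L$, which is a contradiction.
\end{proof}

\begin{theorem}\label{thm:coding}
Let $(X,\sigma)$ be an algebraic action which is either expansive, or finitely presented and of finite entropy. Let $N$ be a finitely generated submodule of $\Delta^1(X)$. If $N$ is finitely presented, or if $\ZG$ has no zero divisors, then $\overline{N}$ has a homoclinic coding.
\end{theorem}

\begin{proof}
Write $X=X_J\subset(\TT^G)^k$, and let the columns of $w\in M_{k\times m}(\ell^1(G))$ be lifts of generators of $N$. Thus $N=\{\pi(wr):r\in(\ZG)^m\}$. The proof has three steps.

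\bigskip
\textbf{Step 1} There is a matrix $R\in M_{m\times l}(\ZG)$ with columns in $\mathcal R_w$ such that
\begin{equation}\label{eq:regular}
z\in\ell^1(G)^{1\times m}\text{ and }zR=0\quad\Longrightarrow\quad z=0.
\end{equation}

As $\ell^1(G)\subset\ell^2(G)$, Lemma~\ref{lem:elek} shows that it suffices to obtain~\eqref{eq:regular} for $z\in(\ZG)^{1\times m}$.

If $N\cong(\ZG)^m/\mathcal R_w$ is finitely presented, then $\mathcal R_w$ is finitely generated, and we let the columns of $R$ be generators. Then $zR=0$ implies $zr=0$ for all $r\in\mathcal R_w$, so $z=0$ by Lemma~\ref{lem:insertion}.

If $\ZG$ has no zero divisors, apply Lemma~\ref{lem:insertion} to the single column $w_i$ with $z=1$. It gives a non-zero $b_i\in\ZG$ with $\pi(w_ib_i)=0$. The diagonal matrix $R$ with entries $b_1,\dots,b_m$ is as required.

\bigskip
From now on let $M=\|R\|$ and $U=wR$. Since the columns of $R$ are relations, $U$ belongs to $M_{k\times l}(\ZG)$. So $\zeta\mapsto U\zeta$ is a continuous homomorphism from $(\TT^G)^l$ to $(\TT^G)^k$. Consider the compact groups
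\[
X_R=\{\zeta\in(\TT^G)^l : R\zeta=0\}\qquad\text{and}\qquad Z=UX_R.
\]

\textbf{Step 2} We have $Z\subset\xi_w(\Sigma^m_M)\subset\overline N$.

\bigskip
Let $\zeta\in X_R$ and let $t$ be its lift with values in $[0,1)$. Then $c=Rt$ is integer valued and bounded by $M$, so $c\in\Sigma_M^m$. Since $w$ is summable and $t$ is bounded, we have $(wR)t=w(Rt)$. Therefore
\[
U\zeta=\pi(Ut)=\pi(wc)=\xi_w(c).
\]
The second inclusion holds because $\xi_w$ is continuous and sends the finitely supported elements of $\Sigma_M^m$, which are dense, into $N$.

\bigskip
\textbf{Step 3} We have $\overline N\subset Z$.

\bigskip
As $Z$ is a closed subgroup of $(\TT^G)^k$, it suffices to show that every character which vanishes on $Z$ also vanishes on $N$. Let $a\in(\ZG)^{1\times k}$ be such a character. Then the character $aU$ of $(\TT^G)^l$ vanishes on $X_R$, so it belongs to the left module generated by the rows of $R$. That is, $aU=bR$ for some $b\in(\ZG)^{1\times m}$. The row $aw-b$ is summable and
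\[
(aw-b)R=aU-bR=0.
\]
By~\eqref{eq:regular} we get $aw=b$. Hence $a\,\pi(wr)=\pi(br)=0$ for all $r\in(\ZG)^m$, and so $a$ vanishes on $N$.

\bigskip
Steps 2 and 3 give $\overline N=\xi_w(\Sigma_M^m)$.
\end{proof}

Note that the proof uses only the compactness of $X_R$, and not any dynamical property such as expansivity.

\begin{corollary}\label{cor:nonexpansive}
Suppose that $\ZG$ is Noetherian and let $(X,\sigma)$ be a finitely generated algebraic action of finite entropy. Then $\overline{\Delta^1(X)}$ has a homoclinic coding. In particular, if $\Delta^1(X)$ is dense, then $X$ has weak, strong and homoclinic specification.
\end{corollary}

\begin{proof}
The action is finitely presented because $\ZG$ is Noetherian. Let $A\in M_{n\times k}(\ZG)$ be given by Lemma~\ref{lem:injective}. The map $y\mapsto Ay$ embeds the right module $W=\{y\in\ell^1(G)^k:\pi(y)\in X\}$ into $(\ZG)^n$, so $W$ is finitely generated. Hence $\Delta^1(X)=\pi(W)$ is finitely generated, and thus finitely presented. Theorem~\ref{thm:coding} and Lemma~\ref{lem:codingspec} give the result.
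\end{proof}

\section{Characterization of specification for expansive actions}

In this section we assume that $\ZG$ is coherent and that $X$ is a finitely presented expansive algebraic action. By Theorem~\ref{thm:CL} we can write $X=X_A$, where the first $k$ rows of $A\in M_{n\times k}(\ZG)$ form a matrix $B$ which is invertible over $\ell^1(G)$. The matrix $C=(B^{-1}\ \ 0)\in M_{k\times n}(\ell^1(G))$ satisfies $CA=I_k$.

By coherence there is a matrix $E$ over $\ZG$ whose rows generate the left module $\{\kappa\in(\ZG)^{1\times n}:\kappa A=0\}$. We set
\[
V=\{u\in(\ZG)^n : Eu=0\}.
\]
The equation $Eu=0$ is a local rule on integer vectors, and it will replace the POTP.

\begin{lemma}\label{lem:fp}
The map $u\mapsto\pi(Cu)$ sends $V$ onto $\Delta(X)$, and its kernel is $A(\ZG)^k$. Consequently $\Delta(X)$ is a finitely presented module.
\end{lemma}

\begin{proof}
Let $u\in V$ and $Q=I_n-AC$. Since $QA=0$, Lemma~\ref{lem:elek} shows that each row of $Q$ is an $\ell^2$ limit of real combinations of rows $\kappa\in(\ZG)^{1\times n}$ with $\kappa A=0$. Each such $\kappa$ satisfies $\kappa u=0$, and multiplication by $u$ is continuous on $\ell^2$. Therefore $Qu=0$, that is,
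\[
A(Cu)=u.
\]
So $\pi(Cu)$ lies in $X$, and it is homoclinic because $Cu$ is summable. If $\pi(Cu)=0$, then $Cu\in(\ZG)^k$ and $u=A(Cu)\in A(\ZG)^k$. Conversely, $A(\ZG)^k$ is contained in $V$ and in the kernel, since $EA=0$ and $CA=I_k$.

By Remark~\ref{rem:summable}, every homoclinic point has a summable lift $y$. The vector $Ay$ is summable and integer valued, so it belongs to $V$, and $C(Ay)=y$. This proves surjectivity.

By coherence $V$ is finitely generated. It is then the image of a homomorphism between finitely generated free modules, so by coherence again it is finitely presented. The same is true of its quotient by the finitely generated submodule $A(\ZG)^k$.
\end{proof}

The next proposition is due to Chung and Li~\cite{CL15} when $\ZG$ is Noetherian, and~\cite{BGL22} treats a large class of other groups. We prove it by counting boundary values and splicing.

\begin{proposition}\label{prop:zero}
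Let $Y=\overline{\Delta(X)}$. Then $\htop(X/Y)=0$.
\end{proposition}

\begin{proof}
We give $X/Y$ the metric $\bar d(x+Y,x'+Y)=\inf_{y\in Y}d(x-x'-y,0)$. Let $\varepsilon>0$. The map $\xi_C$ is continuous on $\Sigma^n_{2\|A\|}$, so there is $K\Subset G$ containing $1_G$ such that $d(\xi_C(c),0)\leq\varepsilon$ whenever $c\in\Sigma^n_{2\|A\|}$ vanishes on $K$. Let $S\Subset G$ be a symmetric set containing $1_G$ and the supports of the entries of $E$.

For $x\in X$, let $\tilde x$ be its lift with values in $[0,1)$ and let $v(x)=A\tilde x$. Then
\[
v(x)\in\Sigma^n_{\|A\|},\qquad Ev(x)=0,\qquad \pi(Cv(x))=x.
\]
Let $F\Subset G$ and suppose that $v(x)$ and $v(x')$ agree on $S^2KF\setminus KF$. By Lemma~\ref{lem:splice}, the vector
\[
u=(v(x)-v(x'))1_{KF}
\]
belongs to $V$. By Lemma~\ref{lem:fp}, the point $y=\pi(Cu)$ belongs to $Y$. We have $x-x'-y=\xi_C(c)$, where $c=v(x)-v(x')-u$ lies in $\Sigma^n_{2\|A\|}$ and vanishes on $KF$. Therefore $d(\sigma^g(x-x'-y),0)\leq\varepsilon$ for all $g\in F$. As $Y$ is shift-invariant, it follows that $\bar d(\sigma^gx+Y,\sigma^gx'+Y)\leq\varepsilon$ for all $g\in F$.

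There are at most $(2\|A\|+1)^{n|S^2KF\setminus F|}$ possible restrictions of $v(x)$ to $S^2KF\setminus KF$. So in $X/Y$ we have
\[
\frac{\log s(\Phi_j,\varepsilon)}{|\Phi_j|}\leq n\log(2\|A\|+1)\,\frac{|S^2K\Phi_j\setminus\Phi_j|}{|\Phi_j|},
\]
and this tends to $0$.
\end{proof}

\begin{theorem}\label{thm:main}
Suppose that $\ZG$ is coherent and let $(X,\sigma)$ be a finitely presented expansive algebraic action. The following are equivalent.
\begin{enumerate}[(i)]
\item $X$ has CPE.
\item $\Delta(X)$ is dense in $X$.
\item $X$ has a homoclinic coding.
\item $X$ has weak specification.
\item $X$ has strong specification.
\item $X$ has homoclinic specification.
\end{enumerate}
\end{theorem}

\begin{proof}
If (i) holds, the factor $X/\overline{\Delta(X)}$ is trivial by Proposition~\ref{prop:zero}, which gives (ii). The module $\Delta(X)=\Delta^1(X)$ is finitely presented by Lemma~\ref{lem:fp}, so Theorem~\ref{thm:coding} shows that (ii) implies (iii). By Lemma~\ref{lem:codingspec}, (iii) implies (iv), (v) and (vi).

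Clearly (v) implies (iv), and (iv) implies (i) by Remark~\ref{rem:specCPE}. Finally, (vi) applied with $F=\{1_G\}$ gives (ii).
\end{proof}

\begin{remark}
Without assuming CPE, the same proof shows that $\overline{\Delta(X)}$ has a homoclinic coding. Thus $X$ is always an extension of an action of zero entropy by a subgroup with specification.
\end{remark}

We can now deduce the conjecture of Chung and Li.

\begin{theorem}\label{thm:conjecture}
An expansive algebraic action of a polycyclic-by-finite group has CPE if and only if it has weak specification. In that case it also has strong and homoclinic specification, and it is a factor of a full shift.
\end{theorem}

\begin{proof}
The group is amenable and its integral group ring is Noetherian. In particular the ring is coherent, and the action, which is finitely generated by Theorem~\ref{thm:CL}, is finitely presented. Now apply Theorem~\ref{thm:main}.
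\end{proof}

The same proof applies to every amenable group for which $\ZG$ is Noetherian.

\begin{corollary}
For an expansive algebraic action of a polycyclic-by-finite group with CPE, the invariant probability measures with finite support are weak-$*$ dense among all invariant probability measures.
\end{corollary}

\begin{proof}
Polycyclic-by-finite groups are residually finite and amenable, so the statement holds for their full shifts by the main theorem of~\cite{Ren18}. By Theorem~\ref{thm:conjecture} the action is a factor of a full shift, and by amenability every invariant measure lifts to an invariant measure on that shift.
\end{proof}

\section{A lamplighter SFT with CPE and without specification}

In this section $G=(\ZZ/2\ZZ)\wr\ZZ$ is the lamplighter group, generated by a lamp $a$ and a translation $t$. The elements $a_i=t^iat^{-i}$ are commuting involutions. They generate the kernel $\Lambda$ of the homomorphism $G\to\ZZ$ which sends $t$ to $1$ and $a$ to $0$.

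\begin{theorem}\label{thm:lamplighter}
There is an algebraic SFT on the lamplighter group which has a dense homoclinic group and CPE but does not have weak specification.
\end{theorem}

We work over the field $\FF_3$, whose additive group we identify with $\frac13\ZZ/\ZZ$. The elements $e_i=(1+a_i)/2$ of $\FF_3G$ are commuting idempotents, and $t^ie_0=e_it^i$. Let
\[
f=e_0(1-t)\qquad\text{and}\qquad X=\{x\in\FF_3^G : fx=0\}.
\]
This is an SFT, and it is the finitely presented expansive algebraic action defined by the two elements $3$ and $(1+a)(1-t)$ of $\ZG$. Its homoclinic points are its finitely supported points. We will use the identity
\begin{equation}\label{eq:shiftf}
t^if=e_i(t^i-t^{i+1})\qquad(i\in\ZZ).
\end{equation}
The idea is that the equation transmits a value along each run of consecutive idempotents $e_i$. Runs can be arbitrarily long, which prevents specification, but every run can be closed off, which gives many homoclinic points. This decomposition into runs is the one used by Dicks and Schick~\cite{DS02} to compute spectral measures on wreath products.

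\begin{claim}\label{claim:nospec}
$X$ does not have weak specification.
\end{claim}

\begin{proof}
Let $\Lambda_n$ be the subgroup generated by $a_0,\dots,a_{n-1}$, and let
\[
p_n=e_0\cdots e_{n-1}=2^{-n}\sum_{\lambda\in\Lambda_n}\lambda.
\]
For $x\in X$ and $0\leq i<n$, multiplying~\eqref{eq:shiftf} by $p_n$ gives $p_nt^ix=p_nt^{i+1}x$. Hence $p_nx=p_nt^nx$. Evaluating at $1_G$ we obtain
\begin{equation}\label{eq:sums}
\sum_{g\in\Lambda_n}x_g=\sum_{g\in t^{-n}\Lambda_n}x_g.
\end{equation}

Suppose that $X$ has weak specification. Take $\varepsilon$ so small that points at distance at most $\varepsilon$ agree at $1_G$, and let $S$ be the corresponding symmetric set. Looking at the images in $\ZZ$, we see that $S\Lambda_n\cap t^{-n}\Lambda_n=\varnothing$ for large $n$. The constant configurations $1$ and $0$ belong to $X$. So some $x\in X$ is equal to $1$ on $\Lambda_n$ and to $0$ on $t^{-n}\Lambda_n$. Then~\eqref{eq:sums} reads $2^n=0$ in $\FF_3$, which is false.
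\end{proof}

\begin{claim}\label{claim:dense}
$\Delta(X)$ is dense in $X$.
\end{claim}

\begin{proof}
The characters of $\FF_3^G$ are the maps $x\mapsto(bx)_{1_G}$ with $b\in\FF_3G$, and the elements of the left ideal $I=\FF_3G\,f$ vanish on $X$. Since $\Delta(X)$ is a shift-invariant subgroup, it suffices to find for each $b\notin I$ a finitely supported $x\in X$ with $bx\neq0$.

Choose $n$ so large that $b=\sum_{j=-n}^nb_jt^j$, where each $b_j$ lies in the group algebra of $\langle a_{-n},\dots,a_{n-1}\rangle$. For $\omega\in\{0,1\}^{\{-n,\dots,n-1\}}$ let
\[
q_\omega=\prod_{\omega_i=1}e_i\prod_{\omega_i=0}(1-e_i).
\]
These idempotents add up to $1$, so we can fix $\omega$ with $q_\omega b\notin I$. As $q_\omega a_i=\pm q_\omega$ for $-n\leq i<n$, there are scalars $\beta_j\in\FF_3$ with $q_\omega b_j=\beta_jq_\omega$.

Partition $\{-n,\dots,n\}$ into the maximal intervals $[r,s]$ such that $\omega_i=1$ for all $r\leq i<s$. If $\omega_i=1$, then $q_\omega(t^i-t^{i+1})=q_\omega t^if\in I$ by~\eqref{eq:shiftf}. Therefore
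\[
q_\omega b=\sum_{j=-n}^n\beta_jq_\omega t^j\equiv\sum_{[r,s]}(\beta_r+\dots+\beta_s)\,q_\omega t^r\pmod I.
\]
So one of these intervals $[r,s]$ satisfies $\beta:=\beta_r+\dots+\beta_s\neq0$. Define
\[
q=q_\omega(1-e_{-n-1})(1-e_n)\qquad\text{and}\qquad x=\sum_{j=r}^st^{-j}q.
\]
The element $q$ is non-zero, since it is a product of non-zero elements supported on distinct direct summands of $\Lambda$. By the maximality of $[r,s]$ we have $e_{r-1}q=e_sq=0$. Using $e_0t^{-j}=t^{-j}e_j$ we get
\[
fx=e_0\bigl(t^{-s}-t^{-(r-1)}\bigr)q=t^{-s}e_sq-t^{-(r-1)}e_{r-1}q=0.
\]
Thus $x$ is a finitely supported point of $X$. The restriction of $bx$ to $\Lambda$ is $\sum_{j=r}^sb_jq=\beta q$, which is not zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lamplighter}]
By Claim~\ref{claim:dense} the homoclinic group is dense, so the asymptotic pairs $(x,x+y)$ with $x\in X$ and $y\in\Delta(X)$ are dense in $X^2$. The Haar measure of $X$ is invariant and fully supported. Hence $X$ has CPE by Theorem~\ref{thm:BG}. By Claim~\ref{claim:nospec} it does not have weak specification.
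\end{proof}

This example depends on the torsion in $G$. For a torsion-free elementary amenable group, the ring $\ZG$ has no zero divisors, and a finitely presented expansive algebraic action with CPE has a dense homoclinic group~\cite[Section 1]{BGL22}. By Theorem~\ref{thm:coding}, specification follows as soon as finitely many homoclinic points generate a dense submodule. We do not know whether this always happens.

\begin{question}
Does every finitely presented expansive algebraic action with CPE of a torsion-free elementary amenable group have weak specification?
\end{question}

\end{document}
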